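\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\parskip \medskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\bP{\mathbb{P}}
\def\bE{\mathbb{E}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cR{\mathcal{R}}
\newcommand{\1}{\mathbf 1}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ent}{\operatorname{Ent}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

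\begin{document}
\title{\bf Folding of Random Walks on Groups:\\
the Swiss Cheese and the Spectral Profile}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the exact exponential cost of reducing by a constant factor the
range of a transient, symmetric, finitely supported random walk on an
arbitrary amenable group. This extends the Swiss cheese theorem of van den
Berg, Bolthausen and den Hollander, with no hypothesis on the growth of the
group and with no scaling limit. We also show that the conditioned range is
locally a random interlacement. As an application, the Swiss cheese is
observed at all large times if and only if the group is virtually nilpotent.
On every other amenable group, at most scales, the rate function is linear and
the walk collapses on a set of negligible size.\\

MSC 2020 \emph{subject classifications.} Primary 60F10, 60B15, 60G50.
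\end{abstract}

\section{Introduction}\label{sec-intro}
The subject of this paper is the {\it range} of a random walk on a group.
Let $\Gamma$ be a group with identity $e$, and let $\mu$ be a symmetric
probability measure whose support is finite and generates $\Gamma$. The walk
$(S_t)_{t\ge0}$ moves from $x$ to $xs$ with probability $\mu(s)$. We write
$\bP_x$ for its law when $S_0=x$, with $\bP=\bP_e$, and $p_t(x,y)$ for its
transition probabilities, with $p=p_1$. We always assume that the walk is
transient. If $H_B^+$ is the first positive time in a finite set $B$, we set
\[
e_B(x):=\bP_x(H_B^+=\infty)\quad(x\in B),\qquad
\capa(B):=\sum_{x\in B}e_B(x),\qquad \gamma:=\capa(\{e\}).
\]
The range $\cR_n:=\{S_0,\dots,S_{n-1}\}$ has about $\gamma n$ points, and we
study the {\it folding} event
\begin{equation}\label{def-A}
\cA_n(\beta):=\big\{|\cR_n|\le(\gamma-\beta)n\big\},\qquad 0<\beta<\gamma .
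\end{equation}

On $\Z^d$, the cost of this event is given by a variational problem
\cite{BBH,Ph}. Our main result is that the discrete form of this problem
gives the cost on every amenable group. To state it, let $P$ be the transition
operator of the walk, let $\Delta:=I-P$, and define the Dirichlet form and the
{\it spectral profile} by
\[
\cE(\phi):=\langle\phi,\Delta\phi\rangle
=\frac12\sum_{x,y}p(x,y)\big(\phi(x)-\phi(y)\big)^2,\qquad
\Lambda(v):=\inf_{1\le|\supp\phi|\le v}\frac{\cE(\phi)}{\|\phi\|_2^2}.
\]
By Kesten's theorem \cite{K59}, $\Gamma$ is amenable exactly when
$\Lambda(v)\to0$ as $v\to\infty$.

We call {\it profile} a finitely supported function $\phi\ge0$ with
$\|\phi\|_2^2\le n$. One should think of $\phi^2$ as an occupation density.
Where this density is $r$, a fraction $1-e^{-\gamma r}$ of the sites is
visited, whereas the same amount of time would normally produce $\gamma r$ new
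sites. The {\it deficit} of $\phi$ is therefore
\[
\cD(\phi):=\sum_{x\in\Gamma}\Phi\big(\phi(x)^2\big),\qquad\text{with}\quad
\Phi(r):=\gamma r-1+e^{-\gamma r},
\]
and we set
\begin{equation}\label{def-J}
J_n(\beta):=\inf\big\{\cE(\phi):\ \phi\text{ a profile with }
\cD(\phi)\ge\beta n\big\}.
\end{equation}

\begin{theorem}\label{theo-main}
Assume that $\Gamma$ is amenable. For any $\beta\in(0,\gamma)$,
\begin{equation}\label{eq-main}
\log\bP\big(\cA_n(\beta)\big)=-(1+o(1))\cdot J_n(\beta),\qquad\text{as }
n\to\infty .
\end{equation}
Moreover, $J_n(\beta)/(n\Lambda(n))$ is bounded away from zero and infinity for
large $n$.
\end{theorem}

For instance, the cost is of order $\sqrt n$ on the Heisenberg group, and of
order $n/(\log n)^2$ on polycyclic groups of exponential growth. The theorem
also covers groups of intermediate growth, and groups whose spectral profile is
irregular or unknown.

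We next describe the walk conditioned on $\cA_n(\beta)$. For a finite nonempty
set $B\subset\Gamma$ and $m\ge1$, let
\[
d_m^B(x):=\sum_{y}p_m(x,y)\cdot\1\{yB\cap\cR_n\ne\emptyset\}.
\]
This is the frequency with which translates of $B$ are hit near $x$. In
particular $d_m:=d_m^{\{e\}}$ is the local density of the range. Random
interlacements at level $u$ are characterized by the fact that they hit each
finite set $B$ with probability $1-e^{-u\capa(B)}$, see \cite{S10,T09}. We say
that a profile $\phi$ is an {\it $\epsilon$-minimizer} if
$\cD(\phi)\ge(\beta-\epsilon)n$ and $\cE(\phi)\le(1+\epsilon)J_n(\beta)$. In
the next two statements, $(m_n)$ is any sequence of integers with
\begin{equation}\label{cond-m}
m_n\to\infty\qquad\text{and}\qquad m_n\Lambda(n)\to0 .
\end{equation}

\begin{theorem}\label{theo-RI}
Assume that $\Gamma$ is amenable. Fix $\beta\in(0,\gamma)$, $\epsilon>0$, and a
finite family of finite nonempty sets $B\subset\Gamma$. Conditionally on
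$\cA_n(\beta)$, with probability tending to one, there is an
$\epsilon$-minimizer $\phi$ such that for all $B$ in the family,
\begin{equation}\label{eq-RI}
\sum_{x\in\Gamma}\Big(d_{m_n}^B(x)-\big(1-e^{-\capa(B)\phi(x)^2}\big)\Big)^2
\le\epsilon n .
\end{equation}
\end{theorem}

One speaks of a {\it Swiss cheese} when the range covers a region of volume of
order $n$ with a density which is close neither to zero nor to one. Our last
result shows that this scenario characterizes polynomial growth.

\begin{theorem}\label{theo-dicho}
Assume that $\Gamma$ is amenable, and let $\beta\in(0,\gamma)$.
\begin{itemize}
\item[(i)] If $\Gamma$ is virtually nilpotent, there is $c>0$ such that
\[
\lim_{n\to\infty}\bP\Big(\big|\{x:\ c\le d_{m_n}(x)\le1-c\}\big|\ge cn\ \Big|\
\cA_n(\beta)\Big)=1 .
\]
\item[(ii)] Otherwise, there is a set $\cN\subseteq\N$ of logarithmic density
one, not depending on $\beta$, such that as $n\to\infty$ in $\cN$,
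\begin{equation}\label{eq-linear}
\log\bP\big(\cA_n(\beta)\big)=-(1+o(1))\cdot\frac\beta\gamma\cdot n\Lambda(n).
\end{equation}
Furthermore, for any $c>0$, the following holds with conditional probability
tending to one along $\cN$. The set $\{d_{m_n}\ge c\}$ has at most $cn$ points,
and before time $n$ the walk spends at least $(\beta/\gamma-c)n$ steps in some
set of at most $cn$ points. If $\Lambda$ is slowly varying, one can take
$\cN=\N$.
\end{itemize}
\end{theorem}

\begin{remark}\label{rem-lamp}
Consider the walk on the lamplighter group $\Z_2\wr\Z$ which randomizes the
current lamp, takes a simple random walk step, and randomizes the new lamp.
Here $\Lambda$ is slowly varying, and as we check in Section~\ref{sec-shape},
\eqref{eq-linear} reads
\[
\log\bP\big(\cA_n(\beta)\big)\sim-\frac\beta\gamma\cdot
\frac{\pi^2(\log2)^2}{2}\cdot\frac{n}{(\log n)^2}.
\]
We do not know whether $\Lambda$ is slowly varying on every group which is not
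virtually nilpotent. This is the only reason for the set $\cN$ in
Theorem~\ref{theo-dicho}. Theorems~\ref{theo-main} and~\ref{theo-RI} hold along
all integers.
\end{remark}

\begin{remark}
The value of \eqref{def-J} does not change if one imposes $\|\phi\|_2^2=n$,
since by amenability the missing mass can be added far away with arbitrarily
small energy. The constraint then takes the form
$\sum_x(1-e^{-\gamma\phi(x)^2})\le(\gamma-\beta)n$, which is the lattice
version of the one in \cite{BBH}.
\end{remark}

\paragraph{Historical Account.}
The study of small ranges begins with Donsker and Varadhan \cite{DV}, who
obtained the asymptotics of $\bE[\exp(-|\cR_n|)]$ on $\Z^d$. In their regime
the walk fills a ball of volume $o(n)$. Deviations on the scale of the mean are
of a different nature. They were determined for the Wiener sausage by van den
Berg, Bolthausen and den Hollander \cite{BBH}, who also proposed the Swiss
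cheese picture. Phetpradap \cite{Ph} carried their theorem over to the simple
random walk on $\Z^d$, so Theorem~\ref{theo-main} is known in that case.

The subsequent work known to us is set in Euclidean space. Asselah and Schapira
\cite{AS17,AS20} obtained the order of moderate deviations, and showed that the
folding region has nearly minimal capacity. Erhard and Poisat \cite{EP} proved
that the minimizer is unique when the deviation is large enough, and that it
describes the conditioned walk. The link between the Swiss cheese and random
interlacements is discussed by Sznitman \cite{S23}. The recent preprint
\cite{Wcap} deals with the capacity of the Wiener sausage. On groups,
$\bE[\exp(-|\cR_n|)]$ has been studied up to constants in the exponent, because
of its connection with return probabilities on wreath products, see Pittet and
Saloff-Coste \cite{PSC} and Erschler \cite{E06}. We are not aware of a sharp
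result for \eqref{def-A} on an amenable group which is not virtually abelian.

The proof in \cite{BBH} wraps the path around a torus, rescales it, and applies
a large deviation principle on a fixed compact space. A general amenable group
has no scaling limit, and may have no nontrivial finite quotient. We proceed
instead as follows. The deficit is a convex function of the occupation density,
so it can be linearized with the help of a potential. This potential is
determined by a small subset of the path, which we extract at random. Using a
random extraction to reduce entropy is the idea of \cite{AS20}, and
linearizing along a small family of gradients comes from the theory of
nonlinear large deviations \cite{CD,Au}. A union bound over the positions of
the extracted points would be too expensive when $\Gamma$ grows fast. We
therefore reveal each point only when the walk first comes near it, and we
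control a Donsker--Varadhan supermartingale whose potential changes along the
way. For the lower bound, the tilted walk need not mix by time $n$. We replace
it by independent loops, which we then splice into one path.

Section~\ref{sec-prelim} contains the facts we need on $\Lambda$ and $J_n$.
Theorem~\ref{theo-main} is proved in Section~\ref{sec-main}, where we first
express the range in terms of the occupation density, and then establish the
upper and the lower bounds. Theorem~\ref{theo-RI} is deduced in
Section~\ref{sec-RI}, and Theorem~\ref{theo-dicho} in Section~\ref{sec-shape}.

\section{Preliminaries on the spectral profile}\label{sec-prelim}
From now on $\Gamma$ is amenable. Distances refer to the Cayley graph given by
the support of $\mu$. We write $\cB(x,r)$ for the closed ball of center $x$ and
radius $r$, and $\cB_r=\cB(e,r)$. Constants $c,C$ never depend on $n$. We set
\[
a_n:=n\Lambda(n),\qquad\text{and}\qquad\rho_t:=\max_xp_t(e,x).
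\]
The sequence $\rho_t$ is nonincreasing. By the theorems of Gromov and
Varopoulos, transience leaves two possibilities, for which we refer to
\cite{VSC,W00,CSC}.
\begin{itemize}
\item[(N)] $\Gamma$ is virtually nilpotent. Then for some integer $D\ge3$, one
has $|\cB_r|\asymp r^D$, $\rho_t\le Ct^{-D/2}$ and $\Lambda(v)\asymp v^{-2/D}$.
Also, any finite set $A$ has at least $c|A|^{1-1/D}$ boundary edges.
\item[(S)] $\Gamma$ has superpolynomial growth. Then for every $D$, one has
$\rho_t\le C_Dt^{-D/2}$ and $\Lambda(v)\ge c_Dv^{-2/D}$.
\end{itemize}
In both cases $\sum_t\rho_t<\infty$, $a_n\ge cn^{1/3}$, and $a_n=o(n)$. Since
$1-\lambda^m\le m(1-\lambda)$ on $[-1,1]$, we have for any $w\in\ell^2(\Gamma)$,
\begin{equation}\label{smooth}
\|P^mw-w\|_2^2\le\sum_{x,y}p_m(x,y)\big(w(x)-w(y)\big)^2\le2m\,\cE(w).
\end{equation}

The only regularity of $\Lambda$ that we need holds on every group. It comes
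from an inequality of Payne--P\'olya--Weinberger type. Such inequalities on
amenable groups are due to Hua and Yadin \cite{HY}, and we include a short
direct proof of the version we use.

\begin{lemma}\label{lem-doubling}
There is $C>0$ such that $\Lambda(v/2)\le C\Lambda(v)$ for all $v\ge2$.
\end{lemma}
\begin{proof}
We may assume that $v$ is large. Take a connected set $A$ with $|A|\le v$, whose
first Dirichlet eigenvalue $\lambda$ is at most $2\Lambda(v)$. Let $\phi$ be
the eigenfunction which is positive on $A$ and has unit norm, and let
$\lambda_2$ be the second eigenvalue. Consider the left-invariant pseudo-metric
\[
\sigma(x,y)^2:=\sum_{g\in\Gamma}\big(\phi(gx)-\phi(gy)\big)^2 .
\]
It satisfies $\sigma(x,xh)=\|\phi-\phi(\cdot\,h)\|_2$ and
$\sum_yp(x,y)\sigma(x,y)^2=2\lambda$. Thus edges have length at most
$C\sqrt\lambda$, while $\sigma(e,h)=\sqrt2$ for $h$ far from $e$. With
$\delta=1/40$, and $v$ large, there is therefore $h$ with
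$3\delta\le\sigma(e,h)\le4\delta$.

If $U$ is a $\sigma$-ball of radius $\delta$, then $U$ and $Uh$ are disjoint,
and $\|\phi\1_{Uh}\|_2\ge\|\phi\1_U\|_2-4\delta$. This forces
$\sum_U\phi^2\le3/4$. Hence
\[
\sum_{x,y}\phi(x)^2\phi(y)^2\sigma(x,y)^2\ge\delta^2/4 .
\]
For any function $\chi$, the variational characterization of $\lambda_2$,
applied to $(\chi-\sum\chi\phi^2)\phi$, gives
\[
(\lambda_2-\lambda)\sum_{x,y}\phi(x)^2\phi(y)^2\big(\chi(x)-\chi(y)\big)^2\le
\sum_{x,y}p(x,y)\phi(x)\phi(y)\big(\chi(x)-\chi(y)\big)^2 .
\]
We take $\chi=\phi(g\,\cdot)$ and sum over $g$. Using
$2\phi(x)\phi(y)\le\phi(x)^2+\phi(y)^2$, we get
$(\lambda_2-\lambda)\delta^2/4\le2\lambda$. Finally, a second eigenfunction
takes both signs. Its positive and negative parts have Rayleigh quotient at
most $\lambda_2$, and one of them is supported on at most $v/2$ points.
\end{proof}

We turn to $J_n$. The function $\Phi$ is convex, with $\Phi(0)=0$,
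$0\le\Phi'(r)\le\min(\gamma,r)$ and $0<\Phi''\le\gamma^2\le1$. It follows that
the derivative of $s\mapsto\Phi(s^2)$ is at most $2s^2$. So, for a profile
$\phi$ and $\delta>0$, the truncated function $\psi=(\phi-\delta)_+$ satisfies
\begin{equation}\label{trunc}
|\supp\psi|\le n/\delta^2,\qquad\cE(\psi)\le\cE(\phi),\qquad
\gamma\|\psi\|_2^2\ge\cD(\psi)\ge\cD(\phi)-2\delta n .
\end{equation}
On the other hand, $\cD(\phi)\ge\gamma\|\phi\|_2^2-|\supp\phi|$. Applying this
to functions of mass $(\beta+\delta)n/\gamma$ supported on at most $\delta n$
points, and using \eqref{trunc} for the opposite bound, we obtain
\begin{equation}\label{bounds-J}
\frac{\beta-2\delta}{\gamma}\cdot n\Lambda(n/\delta^2)\le J_n(\beta)\le
\frac{\beta+\delta}{\gamma}\cdot n\Lambda(\delta n),
\end{equation}
whenever $0<\delta<\gamma-\beta$ and $n\ge1/\delta$. With
Lemma~\ref{lem-doubling}, this shows that $J_n(\beta)\asymp a_n$, which is the
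last assertion of Theorem~\ref{theo-main}. We also need to know that $J_n$ has
no macroscopic jump.

\begin{lemma}\label{lem-cont}
Let $I\subset(0,\gamma)$ be compact and $\epsilon>0$. There is $\eta>0$ such
that for all large $n$ and all $\beta\in I$,
\[
J_n(\beta+\eta)\le J_n(\beta)+\epsilon a_n .
\]
\end{lemma}
\begin{proof}
Let $b=\gamma-\max I$ and $\beta_0=\min I$. Take a profile $\phi$ with
$\cD(\phi)\ge\beta n$ and $\cE(\phi)\le J_n(\beta)+1$. We may assume that
$\cD(\phi)\le(\beta+b/2)n$, since otherwise $\phi$ itself is suitable. Fix
$t\in(0,b/4)$, and let $\delta=t\beta_0/8$ and $\psi=(\phi-\delta)_+$. It is
enough to produce a profile with energy at most $\cE(\phi)+Cta_n$ and deficit
at least $(\beta+\eta)n$, where $C$ does not depend on $t$, and
$\eta=\eta(t,I)>0$.

\underline{Case $\|\psi\|_2^2\le(1-b/4)n$}. Then $\sqrt{1+t}\,\psi$ is a
profile with energy at most $(1+t)\cE(\phi)$. By convexity, its deficit is at
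least $(1+t)(\beta-2\delta)n\ge(\beta+t\beta_0/2)n$.

\underline{Case $\|\psi\|_2^2>(1-b/4)n$}. Then
$|\supp\psi|\ge\gamma\|\psi\|_2^2-\cD(\psi)\ge bn/4$, so the set
$U:=\{\delta^2<\phi^2\le8/b\}$ has at least $bn/8$ points. By
Lemma~\ref{lem-doubling}, there is $\psi_0\ge0$ of unit norm, with
$|\supp\psi_0|\le bn/32$ and $\cE(\psi_0)\le C\Lambda(n)$. Let $Y$ be the
centered Gaussian field with covariance
$k(x,y)=\sum_g\psi_0(gx)\psi_0(gy)$, and let $\chi=\sin Y$. We have $k\ge0$,
$k(x,x)=1$, and
\[
\sum_yk(x,y)=\|\psi_0\|_1^2\le|U|/4,\qquad
\sum_yp(x,y)\big(1-k(x,y)\big)=\cE(\psi_0).
\]
In particular $k\le1/2$ on at least half of $U\times U$. Consider
\[
X_1:=\frac1{|U|^2}\sum_{x,y\in U}\big(\chi(x)-\chi(y)\big)^2,\qquad
X_2:=\sum_{x,y}\phi(x)^2p(x,y)\big(\chi(x)-\chi(y)\big)^2 .
\]
Then $X_1\le4$, $\bE[X_1]\ge c$ and $\bE[X_2]\le Ca_n$. After changing the
constants, we can thus fix a realization with $X_1\ge c$ and $X_2\le Ca_n$. We
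subtract a constant from $\chi$ so that $\sum\chi\phi^2=0$. Now $|\chi|\le2$,
and $\sum_U\chi^2\ge|U|X_1/2\ge cn$.

The functions $\phi_\pm:=\phi\sqrt{1\pm t\chi}$ have the same norm as $\phi$,
and
\[
\cE(\phi_\pm)^{1/2}\le(1+2t)^{1/2}\cE(\phi)^{1/2}+CtX_2^{1/2},
\qquad\text{whence}\quad\cE(\phi_\pm)\le\cE(\phi)+Cta_n .
\]
Since $\Phi$ is convex, and uniformly convex on bounded intervals,
\[
\cD(\phi_+)+\cD(\phi_-)-2\cD(\phi)\ge c(t,I)\sum_{U}\chi^2 .
\]
One of $\phi_+$ and $\phi_-$ is therefore suitable.
\end{proof}

\section{Proof of Theorem~\ref{theo-main}}\label{sec-main}

\subsection{From the range to the occupation density}\label{subsec-local}
For a large integer $T$, let
\[
T':=\lceil T^{9/10}\rceil,\qquad\text{and}\qquad
K(x,y):=\sum_{t=T'}^{T-1}p_t(x,y).
\]
A {\it block sequence} is a family of random paths $Y^j=(Y^j_t)_{0\le t<T}$,
for $0\le j<N$, such that conditionally on
$\cF_j:=\sigma(Y^0,\dots,Y^{j-1},Y^j_0)$, the path $Y^j$ is a random walk
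started at $z_j:=Y_0^j$. One walk, or several independent walks, cut into
pieces of length $T$, give such a sequence. We let $\cR$ be the set of sites
visited by the blocks, and define their {\it occupation density} by
\begin{equation}\label{def-f}
f:=\sum_{j<N}K(z_j,\cdot).
\end{equation}
Note that $x\in\cR B^{-1}$ if and only if $xB$ meets $\cR$.

\begin{proposition}\label{prop-local}
Let $\epsilon>0$, and let $B$ be finite and nonempty. For every large enough
$m$, there are $c>0$ and $T_0$ with the following property. For any block
sequence with $T\ge T_0$ and $NT\le n$, with probability at least
$1-3e^{-cn/T}$,
\begin{equation}\label{local-1}
\big\|P^m\1_{\cR B^{-1}}-\big(1-e^{-\capa(B)f}\big)\big\|_2^2\le\epsilon n,
\end{equation}
and when $B=\{e\}$, also
\begin{equation}\label{local-2}
\Big|\,|\cR|-\sum_x\big(1-e^{-\gamma f(x)}\big)\Big|\le\epsilon n .
\end{equation}
\end{proposition}
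\begin{proof}
Fix $\delta>0$ small in terms of $\epsilon$, and let $A=|B|/\delta^2$. In this
proof $C$ may depend on $A$ and $B$, and the symbol $o(\cdot)$ refers to
$T\to\infty$, with $A,B,m$ fixed, uniformly in $n$ and $N$.

Let $\xi_j(x)$ be the indicator that $Y^j$ hits $xB$, and let
$h_j(x)=\bE[\xi_j(x)\mid\cF_j]$. Decomposing according to the last visit to
$xB$,
\[
h_j(x)=\sum_{t<T}\sum_{b\in B}p_t(z_j,xb)\,\bP_b(H_B^+\ge T-t).
\]
Hence $h_j$ differs from $\sum_be_B(b)K(z_j,\cdot\,b)$ by $o(T)$ in $\ell^1$
norm. Since $h_j\le1$ and $K\le\sum_{t\ge T'}\rho_t=o(1)$, we also have
$\|h_j\|_2^2=o(T)$. Set
\[
F_j:=\sum_{i<j}h_i,\qquad F:=F_N,\qquad w:=1-e^{-\capa(B)f}.
\]

We first observe that $w$ varies slowly. For $a\ge0$, let $w_a=1-e^{-af}$. The
map $r\mapsto1-e^{-ar}$ is nondecreasing and $a$-Lipschitz, and
$\Delta K=P^{T'}-P^T$. Therefore
\begin{equation}\label{energy-w}
\cE(w_a)\le a\langle w_a,\Delta f\rangle\le aN\le an/T .
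\end{equation}
For $b\in B$, one has $\|u(\cdot\,b)-u\|_2^2\le C\cE(u)$ for all $u\in\ell^2$.
We apply this to $u=w_{e_B(b)}$, and use that $F$ differs from
$\sum_be_B(b)f(\cdot\,b)$ by $o(n)$ in $\ell^1$ norm. This gives
\begin{equation}\label{F-w}
\|e^{-F}-(1-w)\|_2^2=o(n),\qquad\text{and if }B=\{e\},\quad
\|e^{-F}-(1-w)\|_1=o(n).
\end{equation}

We now introduce a martingale with values in $\ell^2(\Gamma)$. Let
$u_j=\prod_{i<j}(1-\xi_i)$, so that $u_N=1-\1_{\cR B^{-1}}$. Let $Z_j(x)$ be
the process $u_j(x)e^{F_j(x)}$, stopped at the first $j$ with $F_j(x)>A$. With
the $\cF_j$-measurable function
$c_j:=\1\{F_j\le A\}\,u_je^{F_{j+1}}\le e^{A+1}$, we have
\[
Z_{j+1}-Z_j=c_j(h_j-\xi_j)+c_j\big(1-h_j-e^{-h_j}\big).
\]
Define $X_j:=\sum_{i<j}c_i(h_i-\xi_i)$, and $X:=X_N$. As
$|1-h-e^{-h}|\le h^2$, we get
\begin{equation}\label{bounds-X}
\|Z_N-1-X\|_1=o(n),\qquad\|X_j\|_\infty\le C,\qquad
\|X_{j+1}-X_j\|_1\le CT .
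\end{equation}
Thus $\sum_xX_j(x)$ is a martingale with increments bounded by $CT$. The
increments of $\|P^mX_j\|_2^2$ equal
$\langle P^{2m}(X_{j+1}+X_j),X_{j+1}-X_j\rangle$, and are also bounded by $CT$.
Their conditional mean is
\begin{align*}
\bE\big[\|P^m(X_{j+1}-X_j)\|_2^2\mid\cF_j\big]
&\le C\,\bE\big[\|P^m\xi_j\|_2^2\mid\cF_j\big]\\
&\le C\sum_{s,t<T}\ \sum_{b,b'\in B}
\bE\big[p_{2m}(Y^j_sb^{-1},Y^j_tb'^{-1})\mid\cF_j\big]\\
&\le CT\sum_{t\ge0}\min(\rho_t,\rho_{2m}).
\end{align*}
For $m$ large this is at most $\delta^2T/2$. By Azuma's inequality, with
probability at least $1-3e^{-cn/T}$,
\begin{equation}\label{azuma}
\Big|\sum_xX(x)\Big|\le\delta n,\qquad\text{and}\qquad
\|P^mX\|_2\le\delta\sqrt n .
\end{equation}

It remains to see that \eqref{azuma} implies the result. Write
$w-\1_{\cR B^{-1}}=(1-w)X+r$, with
\[
r=\big(u_N-e^{-F}Z_N\big)+e^{-F}\big(Z_N-1-X\big)+\big(e^{-F}-(1-w)\big)(1+X).
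\]
The first term is bounded by one, and vanishes outside $\{F>A\}$. This set has
at most $|B|n/A=\delta^2n$ points. By \eqref{F-w} and \eqref{bounds-X}, it
follows that $\|r\|_2\le(\delta+o(1))\sqrt n$, and that
$\|r\|_1\le(\delta^2+o(1))n$ when $B=\{e\}$. By \eqref{smooth},
\eqref{energy-w} and the bound on $\|X\|_\infty$,
\[
\|P^mw-w\|_2^2+\big\|P^m\big((1-w)X\big)-(1-w)P^mX\big\|_2^2\le Cm\,\cE(w)
=o(n).
\]
Hence $\|P^m\1_{\cR B^{-1}}-w\|_2\le(2\delta+o(1))\sqrt n$, which is
\eqref{local-1}. When $B=\{e\}$, we write
\[
\sum_xw(x)-|\cR|=\sum_xX(x)-\langle w,P^mX\rangle-\langle w-P^mw,X\rangle
+\sum_xr(x).
\]
Since $\|w\|_2^2\le n$ and $\|X\|_2^2\le Cn$, the right-hand side is at most
$(2\delta+\delta^2+o(1))n$ in absolute value. This is \eqref{local-2}.
\end{proof}

In the rest of the paper we take
\begin{equation}\label{def-T}
T:=\lfloor\Lambda(n)^{-9/10}\rfloor .
\end{equation}
Then $T\to\infty$, $T\le Cn^{3/5}$, and $a_n=o(n/T)$. In particular, the
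exceptional event of Proposition~\ref{prop-local} is negligible at speed $a_n$.

\subsection{The upper bound}\label{subsec-upper}
We cut the walk into $N=\lfloor n/T\rfloor$ blocks, so that $z_j=S_{jT}$, and
we define $f$ by \eqref{def-f}. Then $\|f\|_1=n-o(n)$, and $\cR_n\setminus\cR$
has at most $T$ points. We use the parameters
\[
(q,L):=(T^{-1/4},\log n)\quad\text{in case (N)},\qquad
(q,L):=(T^{-2},T)\quad\text{in case (S)},
\]
and $M:=\lceil3qn/T\rceil$. In case (N) one has $\rho_{T'}\le CT^{-27/20}$ and
$M\le Cn\Lambda(n)^{9/8}$. In case (S) one has $\rho_{T'}\le CT^{-4}$ and
$M\le CnT^{-3}$. So in both cases,
\begin{equation}\label{param}
T\rho_{T'}/q\to0,\qquad ML=o(a_n),\qquad\log(n/M)+\log|\cB_{3T}|\le CL .
\end{equation}

\paragraph{Extraction of a subset.}
Fix the path, and build $U\subseteq\{0,\dots,N-1\}$ by keeping each index
independently with probability $q$. Let
\[
\hat f:=\frac1q\sum_{j\in U}K(z_j,\cdot).
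\]
The mean of $\|\hat f-f\|_2^2$ is at most
$q^{-1}N\|K(e,\cdot)\|_2^2\le nT\rho_{T'}/q$, and that of $|U|$ is at most
$M/3$. By Markov's inequality, for every path we can choose a set $U$ such that
\begin{equation}\label{extract}
|U|\le M,\qquad\text{and}\qquad\|\hat f-f\|_2^2\le3nT\rho_{T'}/q=o(n).
\end{equation}
We fix such a choice, and define the potential
$W:=\Phi'(\hat f)=\gamma(1-e^{-\gamma\hat f})$.

This potential depends on the whole path. To describe it without looking into
the future, we call {\it code} a list $(\tau_i,g_i)_{1\le i\le k}$, with
$k\le M$, $0\le\tau_1\le\dots\le\tau_k<n$ and $g_i\in\cB_{2T}$. By
\eqref{param}, the number of codes is at most
\begin{equation}\label{codes}
\binom{n+M}{M}\cdot|\cB_{2T}|^M\le e^{CML}=e^{o(a_n)}.
\end{equation}
Each code defines the potentials
\[
W_t:=\Phi'\Big(\frac1q\sum_{i:\ \tau_i\le t}K(S_{\tau_i}g_i,\cdot)\Big),
\qquad0\le t\le n .
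\]
They are adapted to the walk, nondecreasing in $t$, and take values in
$[0,\gamma]$.

The {\it true code} of a path has one entry for each $j\in U$. This entry
consists of the first time $\tau$ at which the walk enters $\cB(z_j,2T)$, and
of $g=S_\tau^{-1}z_j$. Since $K(z,\cdot)$ is supported in $\cB(z,T)$, the true
code satisfies
\begin{equation}\label{true}
W_n=W,\qquad\text{and}\qquad W_t=W\ \text{ on }\cB(S_t,T),\quad
\text{for all }t<n .
\end{equation}

Fix $\epsilon>0$. For a given code, the quantities
\[
\langle W_{jT},K(z_j,\cdot)\rangle-\sum_{t=jT}^{(j+1)T-1}W_{jT}(S_t),
\qquad j<N,
\]
are the increments of a supermartingale, and are bounded by $T$. We apply
Azuma's inequality, sum over codes using \eqref{codes}, and then use
\eqref{true}. This shows that with probability at least $1-e^{-cn/T}$,
\begin{equation}\label{good-1}
\Sigma:=\sum_{t<n}W(S_t)\ge\langle W,f\rangle-\epsilon n .
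\end{equation}
We let $\cG$ be the event that \eqref{good-1} and \eqref{local-2} both hold. On
$\cG$,
\begin{equation}\label{good-2}
\sum_x\Phi(f(x))\ge\gamma n-|\cR_n|-\epsilon n-o(n).
\end{equation}

\paragraph{A supermartingale.}
Say that a pair $(\theta,\lambda)$ of nonnegative numbers is {\it admissible}
for a potential $W'$ if, for all finitely supported $\phi\ge0$,
\[
\theta\langle W',\phi^2\rangle\le\cE(\phi)+\lambda\|\phi\|_2^2 .
\]
Let $\lambda_0:=\epsilon\Lambda(n)$.

\begin{lemma}\label{lem-super}
For $n$ large, any code, and any $\theta,\lambda\in[0,1/2]$,
\[
\bE\Big[\exp\Big(\theta\sum_{t<n}W_t(S_t)-(\lambda+\lambda_0)n\Big)\cdot
\1\{(\theta,\lambda)\text{ is admissible for }W_n\}\Big]\le e^{CML}.
\]
\end{lemma}
\begin{proof}
Let $\lambda'=\lambda+\lambda_0$. Suppose that $(\theta,\lambda)$ is admissible
for $W_t$, and write $V_t=\theta W_t$. The operator $P+V_t$ is symmetric and
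has nonnegative entries, so its norm on $\ell^2$ is at most $1+\lambda$. By the
Neumann series, $\cH_t:=\Delta+\lambda'-V_t$ has an inverse which preserves
positivity, and whose norm is at most $1/\lambda_0$. Set
$u_t:=1+\cH_t^{-1}V_t$. Then $u_t\ge1$ and $\cH_tu_t=\lambda'$, so that
\begin{equation}\label{super}
Pu_t\le(1+\lambda'-V_t)\,u_t\le e^{\lambda'-V_t}u_t .
\end{equation}
We use the conventions $W_{-1}=0$ and $u_{-1}=1$. The pair is also admissible
for $W_{t-1}$, and $u_t=u_{t-1}$ unless $t$ is one of the $\tau_i$. We claim
that at such a time
\begin{equation}\label{jump}
u_t(S_t)\le e^{CL}\,u_{t-1}(S_t).
\end{equation}
In case (N), this follows from
$1\le u_{t-1}$ and $u_t\le1+\|V_t\|_2/\lambda_0\le n^C$. In case (S), we use
the identity
\[
u_t-u_{t-1}=\cH_t^{-1}\big((V_t-V_{t-1})u_{t-1}\big),
\]
in which $V_t-V_{t-1}$ is bounded by one and supported in $\cB(S_t,3T)$. By
\eqref{super}, the values of $u_{t-1}$ at two neighbors differ by at most a
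constant factor. Thus $u_{t-1}\le e^{CT}u_{t-1}(S_t)$ on this ball, and
\[
u_t(S_t)\le\big(1+\lambda_0^{-1}|\cB_{3T}|^{1/2}e^{CT}\big)\,u_{t-1}(S_t).
\]
Since $\lambda_0^{-1}\le T^2$ for large $n$, this proves \eqref{jump}.

Now define
\[
\cM_t:=u_t(S_t)\exp\Big(\sum_{s<t}\big(V_s(S_s)-\lambda'\big)\Big)
\]
if $(\theta,\lambda)$ is admissible for $W_t$, and $\cM_t:=0$ otherwise. By
\eqref{super}, $\bE[\cM_t]\le\bE[\cM_{t-1}]$ unless $t$ is one of the $\tau_i$.
By \eqref{jump}, at each of these times we lose at most a factor $e^{CL}$, and
$\cM_0\le e^{CL}$. Hence $\bE[\cM_n]\le e^{CML}$, and the lemma follows since
$u_n\ge1$.
\end{proof}

The next statement contains the upper bound. Its quadratic term will be used in
Section~\ref{sec-RI}.

\begin{proposition}\label{prop-upper}
Fix $\epsilon>0$ and $C_0>0$. For $n$ large and $0<s\le C_0a_n$, the following
holds with probability at least $1-\exp(-s+5\epsilon a_n)$. The event $\cG$
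occurs, and there is a profile $\phi$ with $\cE(\phi)\le s$ and
\begin{equation}\label{eq-upper}
\cD(\phi)\ge\gamma n-|\cR_n|+\frac14\big\|e^{-\gamma\phi^2}-e^{-\gamma f}
\big\|_2^2-4\epsilon n .
\end{equation}
\end{proposition}
\begin{proof}
For $r\ge0$, let
\[
\omega(r):=\sup\big\{\langle W,\phi^2\rangle:\ \phi\text{ a profile with }
\cE(\phi)\le r\big\}.
\]
This function is nonnegative and nondecreasing. It is concave, because
$\cE(\phi)$ is a convex function of $\phi^2$.

We first bound the probability that $\omega(s)\le\Sigma-\epsilon n$. On this
event, let $\alpha\ge0$ be a supergradient of $\omega$ at $s$, and set
$\theta_*:=(\alpha+\epsilon n/s)^{-1}$. For all $r\ge0$,
\[
\omega(r)\le\Sigma-\epsilon n+\alpha(r-s)\le\Sigma+(r-s)/\theta_* .
\]
Let $\lambda_*:=(\theta_*\Sigma-s)/n$. The last display, applied to functions
with $\|\phi\|_2^2=n$, shows that $(\theta_*,\lambda_*)$ is admissible for $W$.
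Taking $r=0$ shows that $\lambda_*\ge0$, and we also have
$\lambda_*\le\theta_*\le C_0\Lambda(n)/\epsilon$. We round $\theta_*$ down and
$\lambda_*$ up to multiples of $\lambda_0$. The resulting pair
$(\theta,\lambda)$ is admissible for $W$, belongs to a deterministic set of
bounded cardinality, and satisfies
\[
\theta\Sigma-(\lambda+\lambda_0)n\ge s-3\epsilon a_n .
\]
By \eqref{true}, $\Sigma=\sum_{t<n}W_t(S_t)$ for the true code. We now use
Lemma~\ref{lem-super} and Markov's inequality, and sum over codes and pairs.
This gives
\[
\bP\big(\omega(s)\le\Sigma-\epsilon n\big)\le
\exp\big(-s+3\epsilon a_n+o(a_n)\big).
\]

So with the announced probability, $\cG$ occurs and
$\omega(s)>\Sigma-\epsilon n$. By \eqref{good-1}, there is then a profile
$\phi$ with $\cE(\phi)\le s$ and $\langle W,\phi^2-f\rangle\ge-2\epsilon n$.
Since $0<\Phi''\le\gamma^2$, we have for all $r,\hat r\ge0$,
\begin{equation}\label{bregman}
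\frac12\big(e^{-\gamma r}-e^{-\gamma\hat r}\big)^2\le
\Phi(r)-\Phi(\hat r)-\Phi'(\hat r)(r-\hat r)\le\frac12(r-\hat r)^2 .
\end{equation}
We take $\hat r=\hat f(x)$, use the lower bound with $r=\phi(x)^2$ and the
upper bound with $r=f(x)$, and sum over $x$. We obtain
\[
\cD(\phi)\ge\sum_x\Phi(f(x))+\langle W,\phi^2-f\rangle
+\frac12\big\|e^{-\gamma\phi^2}-e^{-\gamma\hat f}\big\|_2^2
-\frac12\|f-\hat f\|_2^2 .
\]
Together with \eqref{extract} and \eqref{good-2}, this gives \eqref{eq-upper}.
\end{proof}

Take now $\epsilon<\beta/4$ and $s=J_n(\beta-4\epsilon)-1$. On $\cA_n(\beta)$,
no profile with energy at most $s$ can satisfy \eqref{eq-upper}. Therefore
\[
\log\bP\big(\cA_n(\beta)\big)\le-J_n(\beta-4\epsilon)+5\epsilon a_n+1 .
\]
As $\epsilon$ is arbitrary, Lemma~\ref{lem-cont} yields the upper bound in
\eqref{eq-main}.

\subsection{Lower bound}\label{subsec-lower}
Fix a small $\epsilon>0$. By \eqref{trunc}, there is a profile $\phi$, with
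support $A$, such that
\[
\cE(\phi)\le J_n(\beta+8\epsilon)+1,\qquad\cD(\phi)\ge(\beta+6\epsilon)n,
\qquad|A|\le n/\epsilon^2 .
\]
Let $v:=\|\phi\|_2^2\in[\beta n,n]$ and $k:=\lceil\log n\rceil$. Let $\ell$ be
the largest multiple of $T$ with $2k\ell\le v$, so that $2k\ell=v-o(n)$.

We denote by $\mathbf P$ the law of $2k$ independent walks
$(\omega_i,\omega_i')_{1\le i\le k}$, each with $\ell$ steps and with starting
point uniform in $A$. Let $\cL$ be the event that, for every $i$, the paths
$\omega_i$ and $\omega_i'$ have the same starting point and the same end point,
and that the $2k$ paths visit together at most
\[
r:=\gamma v-(\beta+2\epsilon)n
\]
sites. We first compare $\cL$ with an event for a single walk, and then
estimate its probability.

\paragraph{Splicing the loops.}
We claim that
\begin{equation}\label{splice}
\mathbf P(\cL)\le k!\,(n+1)^{2k}\cdot
\bP\big(|\{S_0,\dots,S_{2k\ell}\}|\le r\big).
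\end{equation}
On $\cL$, the path $\omega_i$ followed by the reversal of $\omega_i'$ is a
loop. Declare two loops adjacent when they share a vertex. In each connected
component, order the loops so that each one, except the first, meets an earlier
one. Starting from the first loop, insert the others one at a time at a common
vertex, after a cyclic shift of their increments. This turns the component into
a single loop with the same set of vertices. Finally, translate these loops so
that they start at $e$, and concatenate them.

The result is a path from $e$, with $2k\ell$ steps, which visits at most $r$
sites. Since $\mu$ is symmetric, its probability under $\bP$ equals the
probability of the original $2k$ paths given their starting points. When these
starting points are known, the original paths can be recovered from the result,
the order in which the loops were used, and the cyclic shift and insertion time
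of each loop. There are at most $k!(n+1)^{2k}$ choices for these data.
Averaging over the starting points gives \eqref{splice}.

\paragraph{Change of measure.}
Consider the Markov chain with transitions $p(x,y)\phi(y)/P\phi(x)$. It is
reversible with respect to
\[
\pi:=\phi\,P\phi/Z,\qquad\text{where}\quad
Z=\langle\phi,P\phi\rangle=v-\cE(\phi)=v-o(n).
\]
Under $\mathbf Q$, we let the pairs $(\omega_i,\omega'_i)$ be independent. The
path $\omega_i$ is this chain started from $\pi$, and $\omega_i'$ is a
conditionally independent copy of $\omega_i$ given its two end points.

The relative entropy of the law of $\omega_i$ under $\mathbf Q$, with respect
to its law under $\mathbf P$, is at most
\[
\log|A|+\ell\sum_x\pi(x)\log\frac{\phi(x)}{P\phi(x)}\le
\log|A|+\frac{\ell\,\cE(\phi)}{Z},
\]
where we used stationarity and $\log t\le t-1$. The same holds for
$\omega'_i$, and the mutual information of $\omega_i$ and $\omega'_i$ is at
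most $2\log|A|$. Thus
\begin{equation}\label{entropy}
\Ent(\mathbf Q\,|\,\mathbf P)\le\frac{2k\ell}{Z}\,\cE(\phi)+4k\log|A|\le
J_n(\beta+8\epsilon)+o(a_n).
\end{equation}
We shall use twice the standard inequality, valid for any event $E$,
\begin{equation}\label{ent-ineq}
\mathbf Q(E)\cdot\log\frac1{\mathbf P(E)}\le
\Ent(\mathbf Q\,|\,\mathbf P)+\log2 .
\end{equation}

Cut the first $\ell$ positions of each of the $2k$ paths into blocks of length
$T$, and let $\cR$ and $f$ be as in Section~\ref{subsec-local}. Let
$W_\phi:=\Phi'(\phi^2)$, and let $\Sigma_\phi$ be the sum of $W_\phi$ over
these $2k\ell$ positions. By Proposition~\ref{prop-local} and Azuma's
inequality, outside an event of $\mathbf P$-probability $Ce^{-cn/T}$, we have
\eqref{local-2} and
\[
\Sigma_\phi\le\langle W_\phi,f\rangle+\epsilon n .
\]
Here we used that the first $T'$ positions of all blocks contribute $o(n)$.
Since $a_n=o(n/T)$, \eqref{entropy} and \eqref{ent-ineq} show that these two
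bounds hold with $\mathbf Q$-probability tending to one.

Under $\mathbf Q$, the variable $\Sigma_\phi$ is a sum of $k$ independent terms
bounded by $n/k$. Its mean is
$2k\ell\langle W_\phi,\pi\rangle=\langle W_\phi,\phi^2\rangle+o(n)$, because
\[
\|\phi\,P\phi-\phi^2\|_1\le\|\phi\|_2\|\Delta\phi\|_2\le
\sqrt{2v\,\cE(\phi)}=o(n).
\]
By Chebyshev's inequality, $\langle W_\phi,f-\phi^2\rangle\ge-2\epsilon n$ with
$\mathbf Q$-probability tending to one. By convexity of $\Phi$, this implies
$\sum_x\Phi(f(x))\ge\cD(\phi)-2\epsilon n$. Then by \eqref{local-2},
\[
|\cR|\le\gamma\|f\|_1-\sum_x\Phi(f(x))+\epsilon n\le
\gamma v-(\beta+3\epsilon)n .
\]
The end points of the paths add at most $k$ sites. We conclude that
$\mathbf Q(\cL)\to1$, and \eqref{ent-ineq} gives
\begin{equation}\label{prob-L}
\log\mathbf P(\cL)\ge-J_n(\beta+8\epsilon)-o(a_n).
\end{equation}

Finally, between times $2k\ell$ and $n$ the walk visits on average at most
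$\gamma(n-v)+\epsilon n$ sites, for $n$ large. By Markov's inequality it visits
at most $\gamma(n-v)+2\epsilon n$ sites with probability at least $\epsilon/2$,
independently of its past. Since $r+\gamma(n-v)+2\epsilon n=(\gamma-\beta)n$,
we deduce from \eqref{splice} and \eqref{prob-L} that
\[
\log\bP\big(\cA_n(\beta)\big)\ge-J_n(\beta+8\epsilon)-o(a_n).
\]
Lemma~\ref{lem-cont} completes the proof of Theorem~\ref{theo-main}. \qed

\section{Proof of Theorem~\ref{theo-RI}}\label{sec-RI}
In this section, constants $C$ depend on $\beta$ and on the family of sets $B$,
but not on $\epsilon$. It is enough to prove the theorem with $C\epsilon$ in
place of $\epsilon$, for all small $\epsilon$.

We apply Proposition~\ref{prop-upper} with $s=J_n(\beta)+6\epsilon a_n$. We also
apply Proposition~\ref{prop-local} to each $B$ in the family, with a common
value of $m$. By Theorem~\ref{theo-main}, the exceptional events have
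probability $o(\bP(\cA_n(\beta)))$. We work on $\cA_n(\beta)$, outside these
events, and let $\phi$ be the profile given by Proposition~\ref{prop-upper}. It
is a $C\epsilon$-minimizer.

We first note that $\cD(\phi)$ cannot be much larger than $\beta n$. Since
$\Phi''$ is decreasing, $\Phi(tr)\ge t^2\Phi(r)$ for $t\in[0,1]$. So if
$\cD(\phi)>\beta n$ and $t^2=\beta n/\cD(\phi)$, the profile $\sqrt t\,\phi$
has deficit at least $\beta n$, and $J_n(\beta)\le ts$. It follows that in all
cases
\[
\cD(\phi)\le\beta n\cdot\big(s/J_n(\beta)\big)^2\le(\beta+C\epsilon)n .
\]
Comparing with \eqref{eq-upper}, we get
\begin{equation}\label{close}
\big\|e^{-\gamma\phi^2}-e^{-\gamma f}\big\|_2^2\le C\epsilon n .
\end{equation}

Let $w_B:=1-e^{-\capa(B)\phi^2}$. As $\capa(B)\ge\gamma$, the map
$r\mapsto r^{\capa(B)/\gamma}$ is Lipschitz on $[0,1]$. Hence \eqref{close} and
\eqref{local-1} give
\[
\big\|P^m\1_{\cR_nB^{-1}}-w_B\big\|_2^2\le C\epsilon n .
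\]
We now apply the contraction $P^{m_n-m}$, and recall that
$d^B_{m_n}=P^{m_n}\1_{\cR_nB^{-1}}$. The function $w_B$ is a Lipschitz function
of $\phi$, so $\cE(w_B)\le Ca_n$. By \eqref{smooth} and \eqref{cond-m},
\[
\|P^{m_n-m}w_B-w_B\|_2^2\le Cm_na_n=o(n).
\]
Thus $\|d^B_{m_n}-w_B\|_2^2\le C\epsilon n$, as required. \qed

\section{Application to the folding region, and proof of
Theorem~\ref{theo-dicho}}\label{sec-shape}
In view of Theorem~\ref{theo-RI}, it remains to describe the
$\epsilon$-minimizers. Again, constants do not depend on $\epsilon$.

\subsection{Polynomial growth}
Assume (N). Let $\phi$ be an $\epsilon$-minimizer with $\epsilon\le\beta/2$,
and let $\delta=\beta/8$. By \eqref{trunc}, the function $(\phi-\delta)_+$ has
squared norm at least $\beta n/4$ and energy at most $Ca_n$. Since
$\Lambda(v)\asymp v^{-2/D}$, its support $\{\phi>\delta\}$ has at least $cn$
points.

Let $u:=\min\big((\phi-\delta/2)_+,\delta/2\big)$. Applying the isoperimetric
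inequality to the level sets of $u$, we get
\[
\sum_{x,y}p(x,y)\,|u(x)-u(y)|\ge cn^{1-1/D}.
\]
As $\cE(u)\le Cn^{1-2/D}$, the Cauchy--Schwarz inequality shows that $u$ varies
along at least $cn$ edges. On at most $Ca_n=o(n)$ of them, $\phi$ changes by
$\delta/2$ or more. Each of the others has an end point in
$\{\delta/2<\phi<\delta\}$.

Thus there are positive constants $c_1$ and $c_2\le1/4$ such that
$2c_2\le1-e^{-\gamma\phi^2}\le1/2$ on at least $c_1n$ sites. If \eqref{eq-RI}
holds with $B=\{e\}$ and $\epsilon\le c_1c_2^2/2$, then
$c_2\le d_{m_n}\le1-c_2$ on at least $c_1n/2$ of these sites. This proves (i).

\subsection{Superpolynomial growth}
Assume (S). We first construct a set $\cN$ of logarithmic density one such
that for every $R\ge1$,
\begin{equation}\label{slow}
\Lambda(Rn)/\Lambda(n/R)\to1,\qquad\text{as }n\to\infty\text{ in }\cN .
\end{equation}
If $\Lambda$ is slowly varying, $\cN=\N$ has this property. In general, let
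$g(j)=-\log\Lambda(2^j)$ for $j\ge0$, and $g(j)=g(0)$ for $j<0$. This sequence
is nondecreasing, and $g(j)=o(j)$ by (S). Hence
\[
b_j:=\sum_{i\ge1}2^{-i}\min\big(1,\,g(j+i)-g(j-i)\big)
\]
tends to zero in Ces\`aro mean. It therefore tends to zero along a set of
indices $j$ of density one. We take for $\cN$ the union of the corresponding
intervals $[2^j,2^{j+1})$.

From now on $n\to\infty$ in $\cN$. By \eqref{bounds-J} and \eqref{slow},
$J_n(\beta)\sim\beta a_n/\gamma$, and Theorem~\ref{theo-main} gives
\eqref{eq-linear}.

Let $\phi$ be an $\epsilon$-minimizer, and $\psi=(\phi-\epsilon)_+$. By
\eqref{trunc},
\[
\Lambda(n/\epsilon^2)\,\|\psi\|_2^2\le(1+\epsilon)J_n(\beta),\qquad\text{and}
\qquad\cD(\psi)\ge(\beta-3\epsilon)n .
\]
For large $n$, the first bound gives $\gamma\|\psi\|_2^2\le(\beta+2\epsilon)n$.
Hence
\[
\sum_x\big(1-e^{-\gamma\psi(x)^2}\big)=\gamma\|\psi\|_2^2-\cD(\psi)\le
5\epsilon n .
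\]
The derivative of $s\mapsto(1-e^{-\gamma s^2})^2$ is at most $4s^2$, so that
\begin{equation}\label{no-cheese}
\big\|1-e^{-\gamma\phi^2}\big\|_2^2\le9\epsilon n .
\end{equation}
By Theorem~\ref{theo-RI}, $\|d_{m_n}\|_2^2\le16\epsilon n$ with conditional
probability tending to one. For $\epsilon$ small, this implies that
$\{d_{m_n}\ge c\}$ has at most $cn$ points.

For the last assertion, we work on the event considered in
Section~\ref{sec-RI}, with its $C\epsilon$-minimizer $\phi$ and the potential
$W=\gamma(1-e^{-\gamma\hat f})$. By \eqref{no-cheese}, \eqref{close} and
\eqref{extract}, $\|W\|_2^2\le C\epsilon n$. So the set
$\{W\ge\epsilon^{1/3}\}$ has at most $C\epsilon^{1/3}n$ points. By convexity
$\Phi(\hat f)\le W\hat f$, and the upper bound in \eqref{bregman} gives
$\langle W,f\rangle\ge\sum_x\Phi(f(x))-o(n)$. With \eqref{good-1} and
\eqref{good-2}, we obtain
\[
\sum_{t<n}W(S_t)\ge(\beta-3\epsilon)n .
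\]
Since $W\le\gamma$, the walk spends at least
$(\beta-3\epsilon-\epsilon^{1/3})n/\gamma$ steps in $\{W\ge\epsilon^{1/3}\}$.
Taking $\epsilon$ small ends the proof of Theorem~\ref{theo-dicho}. \qed

\paragraph{The lamplighter walk.}
To justify Remark~\ref{rem-lamp}, we check that
$\Lambda(v)\sim\pi^2(\log2)^2/(2(\log v)^2)$. Consider the function equal to
$\sin(\pi x/(R+1))$ when the lamplighter is at $x\in[1,R]$ and all lit lamps
are in $[1,R]$, and to zero otherwise. It is supported on $R2^R$ points, and
its Rayleigh quotient is $1-\cos(\pi/(R+1))$. This gives the upper bound.

Conversely, for even $t$, Jensen's inequality gives
$(1-\Lambda(v))^t\le v\,p_t(e,e)$. Moreover $p_t(e,e)\le\bE[2^{-N_t}]$, where
$N_t$ is the number of sites visited in $t$ steps by the simple random walk on
$\Z$. By \cite{DV},
\[
\log\bE[2^{-N_t}]\sim-\min_{R>0}\Big(R\log2+\frac{\pi^2t}{2R^2}\Big).
\]
Write $\Lambda(v)=\pi^2/(2R_0^2)$, and choose $t\sim R_0^3\log2/\pi^2$, so that
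the minimum is attained at $R\sim R_0$. We get $\log v\ge(1-o(1))R_0\log2$,
which is the lower bound.

\end{document}
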